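\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim*}{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of Claim]}{\end{proof}}
\numberwithin{equation}{section}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Geq}{\Gamma^{\mathrm{eq}}}
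\newcommand{\LL}{\mathcal L}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}%
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\newcommand{\ind}{\mathop{\mathpalette\Ind{}}\nolimits}

\title{Primitivity and distributivity in\\ binary homogeneous structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every infinite primitive structure homogeneous in a finite binary language has strong amalgamation and rank 1, answering a question of Simon. In the imprimitive case, we show that algebraic closure and rank are governed by the $\emptyset$-definable equivalence relations, which in a transitive structure form a distributive lattice up to finite index. Neither simplicity nor NIP is assumed. These results rest on a coordinatization theorem valid in every arity: in a structure of finite rank interpretable in a finitely homogeneous structure, the algebraically closed sets form a distributive lattice.
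\end{abstract}

\section{Introduction}

In \cite{Cameron}, Cameron asked for the homogeneous structures in a language of $n$ linear orders. Braunfeld found them for $n=3$, and proposed an answer for all $n$ in two parts \cite{BraunLat, Braun3}. The first, his Primitivity Conjecture, says that a primitive structure is generic once orders that agree up to reversal are identified. The second says that an imprimitive structure is a generic expansion of a distributive lattice of equivalence relations. Simon proved the first part \cite{Simon}, and Braunfeld and Simon the second \cite{BS}.

Koponen found much the same picture in a setting with no orders at all, that of binary homogeneous structures with a simple theory. There the primitive structures are random \cite{KopPrim}, and dividing is controlled by $\emptyset$-definable equivalence relations \cite{KopBin}. This suggests asking how much of the picture is forced by the binary language alone. Genericity is not, as Henson's $2^{\aleph_0}$ digraphs show \cite{Henson}. We prove that the underlying geometry is.

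\begin{definition}
A countable structure is \textit{finitely homogeneous} if it is homogeneous in a finite relational language, and \textit{binary homogeneous} if in addition all relations have arity at most 2. It is \textit{primitive} if its automorphism group is transitive and preserves no non-trivial equivalence relation. It has \textit{no algebraicity} if the pointwise stabilizer of each finite set $B$ has no finite orbit outside $B$. This last condition is equivalent to the strong amalgamation property for its finite substructures \cite{CameronBook}.
\end{definition}

We use the rank of Cherlin and Hrushovski, recalled in \S 2. For orientation, a structure of rank 1 has no equivalence relation with infinitely many infinite classes, even one defined with parameters. Simon showed that binary homogeneous structures have finite rank, and asked the following \cite[\S 7]{Simon}.

\begin{question}\label{que:simon}
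Does every infinite primitive binary homogeneous structure have rank 1?
\end{question}

A companion question, which as far as we know is due to Cherlin, is whether such a structure must have strong amalgamation, as happens throughout the classifications in \cite{Che98, Che22}. Our main result answers both.

\begin{theorem}[The Primitivity Theorem]\label{thm:prim}
Let $\Gamma$ be an infinite primitive binary homogeneous structure. Then $\Gamma$ has rank 1 and no algebraicity, so its age has strong amalgamation. Moreover, every imaginary of $\Gamma$ is interalgebraic with a finite subset of $\Gamma$.
\end{theorem}

In particular, Simon's classification of primitive NIP structures of rank 1 covers all the primitive binary homogeneous NIP structures, and we obtain the following.

\begin{corollary}\label{cor:nip}
In each finite binary language there are, up to isomorphism, only finitely many infinite primitive homogeneous NIP structures.
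\end{corollary}

Imprimitive structures can have algebraicity. In the full product $\mathbb Q^2$ of \cite{Braun3}, a point is determined by another point of its row together with another point of its column. We show that intersecting equivalence classes in this way is the only source of algebraicity.

\begin{definition}
For $a\in\Gamma$ and finite $B\subset\Gamma$, let $[a]_B$ be the intersection of all the classes $a/E$ such that $E$ is a $\emptyset$-definable equivalence relation on $\Gamma$ and the set $a/E$ is definable over at most one element of $B$.

For equivalence relations $E,F$, write $E\preceq F$ if each $E$-class meets only finitely many $F$-classes. We call $E$ and $F$ \textit{commensurable} if $E\preceq F\preceq E$.
\end{definition}

\begin{theorem}\label{thm:imprim}
Let $\Gamma$ be an infinite binary homogeneous structure.
\begin{enumerate}
\item For $a\in\Gamma$ and finite $B\subset\Gamma$, we have $\rk(a/B)=\rk([a]_B)$. In particular, $a$ is algebraic over $B$ iff $[a]_B$ is finite.
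\item If $\Gamma$ is transitive, then the commensurability classes of $\emptyset$-definable equivalence relations, ordered by $\preceq$, form a distributive lattice of length $\rk(\Gamma)$.
\item If $\Gamma$ is transitive, then its age has strong amalgamation iff the intersection of all $\emptyset$-definable equivalence relations other than equality has infinite classes.
\end{enumerate}
\end{theorem}

Both theorems come from a result in which the arity is unrestricted. Here and throughout, algebraic closure is computed in $\Geq$.

\begin{theorem}[Coordinatization]\label{thm:coord}
Let $\Gamma$ have finite rank and be interpretable in a finitely homogeneous structure. Then there is a set $P\subset\Geq$, consisting of finitely many $\Aut(\Gamma)$-orbits and partially ordered by $p\leq q\Leftrightarrow p\in\acl(q)$, such that the sets $P(a)=P\cap\acl(a)$ satisfy the following for all $a,b\in\Geq$.
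\begin{enumerate}
\item $P(a)$ has exactly $\rk(a)$ elements, and $a\in\acl(P(a))$.
\item $P(ab)=P(a)\cup P(b)$.
\end{enumerate}
Thus the sets $\acl(a)$ form a distributive lattice, and any $a,b$ are independent over $\acl(a)\cap\acl(b)$.
\end{theorem}

In model-theoretic terms, $\Gamma$ is one-based and trivial. The earlier results of this kind use a tameness hypothesis in addition to rank. The prototype is the coordinatization theorem for $\omega$-stable $\omega$-categorical structures \cite{CHL}. Onshuus and Simon showed that finitely homogeneous rosy NIP structures have finite rank and are coordinatized by a set of rank 1 \cite{OS}. Baldwin, Freitag and Mutchnik showed that simple finitely homogeneous structures have finite rank and are one-based \cite{BFM}. Without tameness, the closest results we know are Macpherson's theorem that a finitely homogeneous structure interprets no infinite group \cite{Mac}, and Thomas's theorem that there is no binary homogeneous pseudoplane \cite{Thomas}. Corollary \ref{cor:pseudo} extends the latter.

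The proof has three stages. In \S 3, the Hales--Jewett theorem shows that an element of a fixed sort cannot depend on too many independent inputs, and this makes every geometry of rank 1 trivial. The use of Ramsey theory for such a purpose goes back to \cite{Mac}, but here there is no group to work with, and no independence theorem with which to build one. In \S 4, we turn dependence into a common imaginary using only rank calculations. In \S 5, we show that in a binary language the stabilizer of a point fixes each of its coordinates. Theorems \ref{thm:prim} and \ref{thm:imprim} are then read off in \S 6 and \S 7.

\section{Rank and Independence}

This section fixes notation and recalls what we need about rank. Let $\Gamma$ be $\omega$-categorical and let $G=\Aut(\Gamma)$. Letters $a,b,c,\dots$ denote elements of $\Geq$, and we regard finite tuples as elements. Letters $A,B,C$ denote finite subsets of $\Geq$, enumerated when convenient. Elements and tuples from $\Gamma$ itself are called \textit{real}.

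We write $G_C$ for the pointwise stabilizer of $C$, and $a\equiv_C b$ if $a$ and $b$ have the same type over $C$, i.e.\ lie in the same $G_C$-orbit. By $\omega$-categoricity, $G_C$-invariant relations on finitely many sorts are $C$-definable, and $\acl(C)$ meets each sort in a finite set. Each class of a $C$-definable equivalence relation is coded over $C$ by an element of $\Geq$.

\begin{definition}[{\cite[\S 2.2.1]{CH}}]
Let $X$ be a non-empty set definable with parameters in $\Geq$. Then $\rk(X)\geq 0$, and $\rk(X)\geq 1$ iff $X$ is infinite. For $n\geq1$, we have $\rk(X)\geq n+1$ iff there are a definable finite-to-one map $\pi\colon Y\to X$ and a definable map $f\colon Y\to Z$, with $Z$ infinite and $\rk(f^{-1}(z))\geq n$ for all $z\in Z$.

We write $\rk(a/C)$ for the rank of the $G_C$-orbit of $a$, and $\rk(a)$ when $C=\emptyset$.
\end{definition}

\begin{fact}[{\cite[\S 2.2.1]{CH}, \cite[\S 2.4]{Simon}}]\label{fact:rank}
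Suppose $\Gamma$ has finite rank. Then every $\rk(a/C)$ is finite, and the following hold.
\begin{enumerate}
\item $\rk(a/C)=0$ iff $a\in\acl(C)$.
\item If $X$ is non-empty and $C$-definable, then $\rk(X)=\max_{a\in X}\rk(a/C)$.
\item $\rk(a/BC)\leq\rk(a/C)$, and there is $a'\equiv_C a$ with $\rk(a'/BC)=\rk(a/C)$.
\item $\rk(ab/C)=\rk(a/Cb)+\rk(b/C)$.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Lemma 7.1]{Simon}}]\label{fact:binary}
Every binary homogeneous structure has finite rank.
\end{fact}

From now on $\Gamma$ has finite rank. We write $a\ind_C b$, and call $a$ and $b$ \textit{independent} over $C$, if $\rk(a/Cb)=\rk(a/C)$. A finite family is independent over $C$ if its rank over $C$ is the sum of the ranks of its members over $C$. The following consequences of Fact \ref{fact:rank} will be used without comment.
\begin{itemize}
\item Independence is symmetric, and $a\ind_C bd$ iff $a\ind_C b$ and $a\ind_{Cb}d$.
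\item If $a\ind_C b$, then $\acl(Ca)\cap\acl(Cb)=\acl(C)$.
\item Every type over $C$ has arbitrarily large finite families of realizations that are independent over $C$.
\item Rank is submodular: $\rk(a/C)+\rk(abd/C)\leq\rk(ab/C)+\rk(ad/C)$.
\item If $\rk(c/C)=1$, then either $c\ind_C b$ or $c\in\acl(Cb)$. So two elements of rank 1 over $C$ are either independent or interalgebraic over $C$.
\end{itemize}
When a proof says that we \textit{work over $C$}, all types, closures, ranks and independence statements in it have $C$ added to their base.

\begin{lemma}\label{lemma:nonorth}
If $a\notin\acl(C)$, there are $d$ and $c$ with $d\ind_C a$, $c\in\acl(Cda)$ and $\rk(c/Cd)=1$.
\end{lemma}
\begin{proof}
Work over $C$, and let $n=\rk(a)$. If $n=1$, take $d$ empty and $c=a$. Otherwise, let $X$ be the orbit of $a$, and let $\pi\colon Y\to X$ and $f\colon Y\to Z$ be $d$-definable maps witnessing $\rk(X)\geq n$. Choose $c\in Z\setminus\acl(d)$ and $y\in f^{-1}(c)$ with $\rk(y/dc)\geq n-1$. Then $a'=\pi(y)$ is interalgebraic with $y$ over $d$, so $c\in\acl(da')$ and
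\[ n\geq\rk(a'/d)=\rk(y/dc)+\rk(c/d)\geq (n-1)+1. \]
Thus $a'\ind d$ and $\rk(c/d)=1$. Now apply an automorphism taking $a'$ to $a$.
\end{proof}

\section{Triviality}

In this section and the next, $\Gamma$ has finite rank and is interpretable in a finitely homogeneous structure $N$. We make no assumption on the rank of $N$. The goal of this section is the following.

\begin{proposition}\label{prop:trivial}
Suppose $a\ind_C b$, $c\in\acl(Cab)$ and $\rk(c/C)=1$. Then $c\in\acl(Ca)$ or $c\in\acl(Cb)$.
\end{proposition}

Two lemmas are needed. The first is the only place where $N$ is used, and it is important that its bound does not depend on $C$ or on the sorts of the $a_t$.

\begin{lemma}\label{lemma:grid}
For every sort $S$ of $\Geq$ there is an $n\geq 1$ with the following property. If $a_1,\dots,a_n$ are independent over $C$ and $c\in S\cap\acl(Ca_1\dots a_n)$, then $c\in\acl(C\cup\{a_s : s\neq t\})$ for some $t$.
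\end{lemma}

\begin{lemma}\label{lemma:corr}
Suppose $c\equiv_C c'$ have rank 1 over $C$, that neither lies in $\acl(Cg)$, and that $c'\in\acl(Cgc)$. Then $c'\in\acl(Cc)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:trivial}]
Work over $C$, and suppose $c\notin\acl(a)\cup\acl(b)$. Let $r=\rk(b)$, and let $a_0c_0,\dots,a_rc_r$ be realizations of $\tp(ac/b)$ that are independent over $b$. Put $\bar a=a_0\dots a_r$. As $a\ind b$, the family $b,a_0,\dots,a_r$ is independent. In particular $b\ind_{a_i}\bar a$. Since $c_i\in\acl(a_ib)\setminus\acl(a_i)$, we get $c_i\notin\acl(\bar a)$.

So each $c_i$ has rank 1 over $\bar a$, while $\rk(c_0\dots c_r/\bar a)\leq\rk(b)=r$. Take a minimal set $J$ such that $(c_h)_{h\in J}$ is not independent over $\bar a$. It contains two distinct indices $i,j$. Let $g$ consist of $\bar a$ and the $c_h$ with $h\in J\setminus\{i,j\}$. By minimality, $c_i,c_j\notin\acl(g)$ and $c_j\in\acl(gc_i)$. Lemma \ref{lemma:corr} gives $c_j\in\acl(c_i)$. But $c_j\ind_b c_i$, so $c_j\in\acl(b)$, a contradiction.
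\end{proof}

\begin{corollary}\label{cor:pairwise}
If $c_1,\dots,c_m$ have rank 1 over $C$ and are pairwise independent over $C$, then they are independent over $C$.
\end{corollary}
\begin{proof}
By induction, $c_1,\dots,c_{m-1}$ are independent over $C$. If $c_m\in\acl(Cc_1\dots c_{m-1})$, repeated use of Proposition \ref{prop:trivial} puts $c_m$ in some $\acl(Cc_i)$ with $i<m$.
\end{proof}

\subsection{Uniform Arrays}

Naming finitely many elements preserves finite homogeneity, so we may assume the interpretation of $\Gamma$ in $N$ uses no parameters. Fix a sort $S$ of $\Geq$. It is the image of a $\emptyset$-definable subset of some $N^\ell$ under an $\Aut(N)$-equivariant map. We call a preimage of $c\in S$ a \textit{representative} of $c$. If two finite sequences of representatives have the same type in $N$, then the sequences they represent have the same type in $\Geq$.

Fix $k\geq2$ bounding the arities of the relations of $N$. By homogeneity, the type of a finite sequence of $\ell$-tuples is determined by the types of its subsequences of length at most $k$. We write $[n]=\{1,\dots,n\}$.

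\begin{definition}
Let $I=\{0,\dots,K-1\}$, with $K\geq k$. An \textit{$n$-dimensional array} is a family $(x_\eta)_{\eta\in I^n}$ of elements of $N^\ell$, where we view $\eta$ as a function $[n]\to I$. The \textit{pattern} of $(\eta_1,\dots,\eta_k)$ records, for all $t\in[n]$ and $i,j\in[k]$, whether $\eta_i(t)$ is less than, equal to, or greater than $\eta_j(t)$. The array is \textit{uniform} if the type of $(x_{\eta_1},\dots,x_{\eta_k})$ in $N$ depends only on the pattern of $(\eta_1,\dots,\eta_k)$. The resulting function from patterns to types is then its \textit{scheme}.
\end{definition}

We use two standard results, both in \cite{GRS}.

\begin{fact}[Product Ramsey theorem]
Given $n,r,K$ and $s_1,\dots,s_n$, every large enough finite set $I'$ has the following property. For each $r$-coloring of $\prod_t\binom{I'}{s_t}$, there are $I_1,\dots,I_n\subseteq I'$ of size $K$ such that $\prod_t\binom{I_t}{s_t}$ is monochromatic.
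\end{fact}

A $k$-tuple of indices with a given pattern amounts to a choice, in each coordinate, of a set of values of prescribed size. Applying the theorem once for each pattern, we see that any large enough $n$-dimensional array becomes uniform when restricted to a suitable box $I_1\times\dots\times I_n$ with sides of size $K$, each $I_t$ being identified with $I$ in increasing order.

\begin{fact}[Hales--Jewett theorem]\label{fact:hj}
Given $k$ and $r$, there is an $n$ with the following property. For each $r$-coloring of the functions $[n]\to[k]$, there are a non-empty $W\subseteq[n]$ and functions $w_1,\dots,w_k$ of the same color, all agreeing outside $W$, such that $w_j$ has constant value $j$ on $W$.
\end{fact}

\subsection{Proof of Lemma \ref{lemma:grid}}

The plan is to vary the inputs $a_t$ separately, producing an array of conjugates of $c$. In this array we will find two configurations of the same type, one using few inputs and the other using a private input for each of its members.

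\begin{proof}[Proof of Lemma \ref{lemma:grid}]
There are only finitely many schemes of uniform $k$-dimensional arrays, say at most $r$. Let $n$ be given by Fact \ref{fact:hj} for $k$ and $r$. Suppose $C,a_1,\dots,a_n,c$ is a counterexample for this $n$. Let $R=\sum_t\rk(a_t/C)$, choose $m\geq 2$ with
\begin{equation}\label{eq:m}
m^k>\rk(C)+Rm^{k-1},
\end{equation}
and let $I=\{0,\dots,m^k-1\}$.

\begin{claim*}
There are a family $(a_{t,i})_{t\in[n],\,i\in I}$ independent over $C$, and elements $c_\eta\in S$ with representatives $x_\eta$ for $\eta\in I^n$, such that $(x_\eta)$ is uniform and
\[ a_{1,\eta(1)}\dots a_{n,\eta(n)}c_\eta\equiv_C a_1\dots a_nc\quad\text{for all }\eta\in I^n. \]
\end{claim*}
\begin{claimproof}
Start with a much larger index set $I'$. For $t=1,\dots,n$ in turn, let $B$ consist of $C$ and all members of the current family other than $a_t$. Replace $a_t$ by realizations $(a_{t,i})_{i\in I'}$ of $\tp(a_t/B)$ that are independent over $B$. At each step the family remains independent over $C$, and every transversal retains the type of $a_1\dots a_n$ over $C$. So we can choose $c_\eta$ and $x_\eta$ for all $\eta\in (I')^n$. Now restrict to a box on which the array is uniform.
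\end{claimproof}

For every $\eta\in I^n$ and $t\in[n]$, we have
\begin{equation}\label{eq:private}
c_\eta\notin\acl\bigl(C\cup\{a_{s,i} : (s,i)\neq(t,\eta(t))\}\bigr).
\end{equation}
Indeed, let $B_0=C\cup\{a_{s,\eta(s)}:s\neq t\}$. Then $c_\eta\in\acl(B_0a_{t,\eta(t)})\setminus\acl(B_0)$, and $a_{t,\eta(t)}$ is independent over $B_0$ from the set in \eqref{eq:private}.

For each $w\colon[n]\to[k]$, the $k$-dimensional array $(x_{\iota\circ w})_{\iota\in I^k}$ is uniform. Color $w$ by the scheme of this array, and take $W,w_1,\dots,w_k$ as in Fact \ref{fact:hj}.

Write each $u\in I$ in base $m$ with $k$ digits, allowing leading zeros. For $j\in[k]$, let $\iota_u(j)<m^{k-1}$ be the number obtained by deleting the $j$th digit. This defines $\iota_u\in I^k$. Note that if $u<u'$ and the most significant digit at which they differ is not the $j$th, then $\iota_u(j)<\iota_{u'}(j)$. Define $\eta_u,\theta_u\in I^n$ by
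\[ \eta_u=\iota_u\circ w_1,\qquad
\theta_u(t)=\begin{cases} u & \text{if } t\in W,\\ \eta_u(t) & \text{if } t\notin W.\end{cases} \]

\begin{claim*}
The sequences $(x_{\eta_u})_{u\in I}$ and $(x_{\theta_u})_{u\in I}$ have the same type in $N$.
\end{claim*}
\begin{claimproof}
It suffices to compare the subsequences indexed by any $u_1<\dots<u_k$. Each of the $k-1$ pairs $u_i,u_{i+1}$ has one most significant digit of difference, so some $j\in[k]$ is not among these positions. Then $\iota_{u_1}(j)<\dots<\iota_{u_k}(j)$.

The indices $\theta_{u_i}$ and $\iota_{u_i}\circ w_j$ agree outside $W$. At a coordinate in $W$ their values are $u_i$ and $\iota_{u_i}(j)$, both of which strictly increase with $i$. So $(\theta_{u_i})_i$ and $(\iota_{u_i}\circ w_j)_i$ have the same pattern. Using first uniformity, and then that $w_j$ and $w_1$ have the same color, we get
\[ (x_{\theta_{u_i}})_{i\in[k]}\equiv(x_{\iota_{u_i}\circ w_j})_{i\in[k]}\equiv(x_{\iota_{u_i}\circ w_1})_{i\in[k]}=(x_{\eta_{u_i}})_{i\in[k]}. \qedhere\]
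\end{claimproof}

Thus $(c_{\eta_u})_{u\in I}$ and $(c_{\theta_u})_{u\in I}$ have the same type in $\Geq$, and so the same rank. The first sequence is algebraic over $C$ and the $a_{t,i}$ with $i<m^{k-1}$, so its rank is at most $\rk(C)+Rm^{k-1}$. For the second, fix $t\in W$. The values $\theta_u(t)=u$ are distinct, so by \eqref{eq:private} no $c_{\theta_u}$ is algebraic over the others. Its rank is therefore at least $m^k$, contradicting \eqref{eq:m}.
\end{proof}

\subsection{Proof of Lemma \ref{lemma:corr}}

We view $g$ as the parameter of a finite-to-finite correspondence taking $c$ to $c'$, and compose many independent copies of it.

\begin{proof}[Proof of Lemma \ref{lemma:corr}]
Let $n$ be given by Lemma \ref{lemma:grid} for the sort of $c$. Work over $C$, and suppose $c'\notin\acl(c)$. Note that $g\ind c$, and that $c$ and $c'$ are interalgebraic over $g$. Put $c_0=c$. Since $c\equiv c'$, we may successively choose $g_t,c_t$ for $t\in[n]$ with
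\[ c_{t-1}g_tc_t\equiv cgc'\qquad\text{and}\qquad g_tc_t\ind_{c_{t-1}}c_0g_{<t}. \]
Then $c_t\in\acl(c_0g_{\leq t})$. As $g_t\ind c_{t-1}$, we have $g_t\ind c_0g_{<t}$, and so $g_1,\dots,g_n$ are independent over $c_0$.

By Lemma \ref{lemma:grid}, there is a $t$ with $c_n\in\acl(c_0g_{<t}g_{>t})$. Running the correspondences backwards gives $c_t\in\acl(c_ng_{>t})$, so $c_t\in\acl(c_0g_{<t}g_{>t})$. Since also $c_t\in\acl(c_0g_{<t}g_t)$ and $g_t\ind_{c_0g_{<t}}g_{>t}$, we get $c_t\in\acl(c_0g_{<t})$. By the choice of $g_tc_t$, this forces $c_t\in\acl(c_{t-1})$, a contradiction.
\end{proof}

\section{Coordinatization}

In this section, we prove Theorem \ref{thm:coord}. In stable theories, the passage from types of rank 1 to the whole structure uses canonical bases; compare \cite{CHL, Goode}. Our substitute is the following lemma, which removes the auxiliary parameter $d$ from Lemma \ref{lemma:nonorth}. The corresponding step in \cite{OS} uses NIP, through the classification of sets of rank 1.

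\begin{lemma}\label{lemma:descent}
Suppose $d\ind_C a$, $c\in\acl(Cda)$ and $\rk(c/Cd)=1$. Then there is an $e\in\acl(Ca)\cap\acl(Cdc)$ with $\rk(e/C)=1$.
\end{lemma}

We derive the theorem first and prove the lemma afterwards. Lemmas \ref{lemma:nonorth} and \ref{lemma:descent} immediately give the following.

\begin{corollary}\label{cor:rankone}
If $a\notin\acl(C)$, then $\acl(Ca)$ contains an element of rank 1 over $C$.
\end{corollary}

\begin{corollary}\label{cor:onebased}
If $a$ and $b$ are not independent over $C$, then $\acl(Ca)\cap\acl(Cb)\neq\acl(C)$.
\end{corollary}
\begin{proof}
We induct on $\rk(a/C)$, which is positive. Take $d\in\acl(Ca)$ of rank 1 over $C$. If $d\in\acl(Cb)$ we are done, so assume $d\ind_C b$. Then $a$ and $b$ are not independent over $Cd$, and $\rk(a/Cd)<\rk(a/C)$. By induction, some $c\in\acl(Ca)\cap\acl(Cdb)$ is not algebraic over $Cd$. By Corollary \ref{cor:rankone}, we may take $\rk(c/Cd)=1$. Lemma \ref{lemma:descent}, with $b$ in place of $a$, now gives an element of rank 1 over $C$ in $\acl(Cb)\cap\acl(Cdc)\subseteq\acl(Cb)\cap\acl(Ca)$.
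\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coord}]
The lattice theory used here is in \cite{Gratzer}. Let $\LL=\{\acl(a):a\in\Geq\}$, ordered by inclusion, and put $\rk(\acl(a))=\rk(a)$. This function is well defined and strictly increasing. If $e$ has maximal rank in $\acl(a)\cap\acl(b)$, then $\acl(a)\cap\acl(b)=\acl(e)$. So $\LL$ is a lattice, with $\acl(a)\vee\acl(b)=\acl(ab)$. Corollary \ref{cor:onebased} gives $a\ind_e b$, so
\[ \rk(X\vee Y)+\rk(X\cap Y)=\rk(X)+\rk(Y)\quad\text{for }X,Y\in\LL. \]
Hence $\LL$ is modular.

If $\LL$ is not distributive, it contains a diamond: distinct elements $\acl(a),\acl(b),\acl(d)$ with a common pairwise meet $\acl(e)$ and a common pairwise join. Take $c\in\acl(d)$ of rank 1 over $e$. We have $a\ind_e b$ and $c\in\acl(ab)$, so by Proposition \ref{prop:trivial}, $c$ lies in $\acl(a)$ or $\acl(b)$. Then $c\in\acl(e)$, a contradiction. So $\LL$ is distributive.

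By Corollary \ref{cor:rankone}, every maximal chain from $\acl(\emptyset)$ to $X$ has length $\rk(X)$. A distributive lattice of finite length $n$ has exactly $n$ join-irreducible elements, not counting the bottom, and their join is the top. Moreover, a join-irreducible element below $X\vee Y$ is below $X$ or below $Y$. Thus the join-irreducibles of $\LL$ satisfy (1) and (2). Every imaginary is definable over a real tuple, so each join-irreducible lies below $\acl(a)$ for a single $a\in\Gamma$. Hence they form finitely many orbits.

It remains to view them as imaginaries. Choose one join-irreducible $X=\acl(e)$ from each orbit, and let $p_X$ code the finite set $\{e' : e'\equiv e,\ \acl(e')=X\}$. Then $\acl(p_X)=X$, and $p_X$ has the same stabilizer as $X$. So $X\mapsto p_X$ extends to an equivariant injection from the join-irreducibles into $\Geq$, and we let $P$ be its image.
\end{proof}

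We call the elements of $P(a)$ the \textit{coordinates} of $a$. Each $P(a)$ is a down-set of $P$, and $P(p)=\{q:q\leq p\}$ for $p\in P$. By Theorem \ref{thm:coord} and the additivity of rank,
\begin{equation}\label{eq:dictionary}
\rk(a/C)=|P(a)\setminus P(C)|,\qquad\qquad a\ind_C b\iff P(a)\cap P(b)\subseteq P(C).
\end{equation}

A \textit{weak pseudoplane} is a non-empty incidence structure in which each point is on infinitely many lines, each line has infinitely many points, and two distinct lines share only finitely many points.

\begin{corollary}\label{cor:pseudo}
A structure satisfying the hypotheses of Theorem \ref{thm:coord} interprets no weak pseudoplane.
\end{corollary}
\begin{proof}
Suppose one is interpreted over $C$. Choose a point $a$ on a line $b$ with $\rk(ab/C)$ maximal. Then $a\notin\acl(Cb)$ and $b\notin\acl(Ca)$. Take $p\in P(a)\setminus P(Cb)$, and a line $b'\neq b$ with $b'\equiv_{Cap}b$. Then $p\notin P(Cb)\cup P(Cb')=P(Cbb')$, so $a\notin\acl(Cbb')$. As $a$ is on both lines, they share infinitely many points.
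\end{proof}

\begin{remark}
Neither hypothesis of Theorem \ref{thm:coord} can be dropped. An infinite vector space over a finite field has rank 1, but its subspaces do not form a distributive lattice. The generic meet-tree is finitely homogeneous in a suitable language, but the meet of two incomparable elements violates (2).
\end{remark}

\subsection{Sunflowers}

\begin{definition}
A finite family is a \textit{$\rho$-sunflower over $C$} if, for each $j\geq1$, every $j$ of its members have joint rank $1+j\rho$ over $C$.
\end{definition}

These are the ranks one would see if the members shared an element of rank 1 and were independent over it. We show that the ranks alone produce a shared element. The last step of the proof, comparing everything with one generic element, is familiar from gluing arguments such as those in \cite[\S 2]{OS}.

\begin{lemma}\label{lemma:sunflower}
Let $y_1,y_2,y_3,y_4$ lie in one sort and form a $\rho$-sunflower over $C$. Then $\dcl(Cy_1y_2)\cap\dcl(Cy_3y_4)$ contains an element that is not algebraic over $C$.
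\end{lemma}
\begin{proof}
Work over $C$. For pairs $u=(u^1,u^2)$ and $v=(v^1,v^2)$ from the given sort, write $u\sim v$ if $u^1,u^2,v^1,v^2$ is a $\rho$-sunflower. This relation is symmetric and invariant, and $u\sim v$ implies $\rk(u/v)=2\rho$.

\begin{claim*}
If $u\sim v\sim w$ and $u\ind_v w$, then $u\sim w$.
\end{claim*}
\begin{claimproof}
We have $\rk(uvw)=1+6\rho$. The entry $v^1$ has rank $1+\rho$, and each of the other five entries has rank $\rho$ over it, so these five are independent over $v^1$. The same holds for $v^2$. Thus any $j$ of the six entries that include $v^1$ or $v^2$ have rank $1+j\rho$.

Now let $s$ consist of $j\geq1$ of the four entries of $u$ and $w$. By submodularity,
\[ \rk(s)\leq\rk(sv^1)+\rk(sv^2)-\rk(sv^1v^2)=1+j\rho. \]
Also, $v^1$ has rank $\rho$ over each entry of $s$, so $\rk(s)\geq\rk(sv^1)-\rho=1+j\rho$.
\end{claimproof}

The connected components of $\sim$ are the classes of an invariant, and hence definable, equivalence relation. Let $u=(y_1,y_2)$, and let $e$ code its component. Since $u\sim(y_3,y_4)$, we have $e\in\dcl(y_1y_2)\cap\dcl(y_3y_4)$.

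Take $u'\equiv_e u$ with $u'\ind_e u$, and a path $u=u_0\sim u_1\sim\dots\sim u_h=u'$. As $u$ has a neighbor, we may choose $z\sim u$ with $z\ind_u u_1\dots u_h$. So $\rk(z/u_0\dots u_h)=2\rho$. If $i<h$ and $z\sim u_i$, then also $\rk(z/u_i)=2\rho$. Hence $z\ind_{u_i}u_{i+1}$, and the claim gives $z\sim u_{i+1}$. By induction, $z\sim u'$. Therefore
\[ \rk(u/e)=\rk(u'/e)=\rk(u'/u)=\rk(u'/uz)\leq\rk(u'/z)=2\rho<\rk(u), \]
and so $e$ is not algebraic.
\end{proof}

\subsection{Proof of Lemma \ref{lemma:descent}}

\begin{proof}[Proof of Lemma \ref{lemma:descent}]
Work over $C$. Let $\rho=\rk(d)$ and $n=\rk(a)$, and note that $\rk(dc/a)=\rho$. For $i\in[3n+1]$, take realizations $y_i=d_ic_i$ of $\tp(dc/a)$ that are independent over $a$. Let $\bar d$ list all the $d_i$, and use a subscript $J$ for the subfamily indexed by $J$. As $d\ind a$, the family consisting of $a$ and the $d_i$ is independent. So $a\ind_{d_J}\bar d$, and since $c_J\in\acl(ad_J)$,
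\begin{equation}\label{eq:J}
\rk(c_J/\bar d)=\rk(c_J/d_J)\quad\text{for every }J.
\end{equation}

In particular, each $c_i$ has rank 1 over $\bar d$. Together they have rank at most $n$ over $\bar d$, since they lie in $\acl(a\bar d)$. By Corollary \ref{cor:pairwise}, they fall into at most $n$ classes under interalgebraicity over $\bar d$. So one class contains four of them, say $c_1,\dots,c_4$. By \eqref{eq:J}, every non-empty $J\subseteq[4]$ has $\rk(y_J)=|J|\rho+1$. That is, $y_1,\dots,y_4$ is a $\rho$-sunflower.

Lemma \ref{lemma:sunflower} gives $e\in\dcl(y_1y_2)\cap\dcl(y_3y_4)$ with $\rk(e)\geq1$. Since $y_1y_2\ind_a y_3y_4$, we have $e\in\acl(a)$. Hence $\rk(y_1/e)\geq\rk(y_1/a)=\rho$ and $\rk(y_2/ey_1)\geq\rk(y_2/ay_1)=\rho$. But
\[ \rk(e)+\rk(y_1/e)+\rk(y_2/ey_1)=\rk(y_1y_2)=1+2\rho, \]
so $\rk(e)=1$ and $\rk(y_1/e)=\rho$. Then $\rk(ey_1)=1+\rho=\rk(y_1)$, which gives $e\in\acl(y_1)$. Finally, apply an automorphism fixing $a$ and taking $y_1$ to $dc$.
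\end{proof}

\section{Coordinates in a Binary Language}

For the rest of the paper, $\Gamma$ is infinite and binary homogeneous. By Fact \ref{fact:binary}, Theorem \ref{thm:coord} applies to $\Gamma$. Beyond this, we use the binary language only through the following consequence of homogeneity, for real elements $b,b'$ and real sets $A,A'$:
\begin{equation}\label{eq:binary}
b\equiv_A b'\ \text{ and }\ b\equiv_{A'}b'\quad\Longrightarrow\quad b\equiv_{AA'}b'.
\end{equation}
In this section, we prove that a point cannot have two conjugate coordinates.

\begin{proposition}\label{prop:rigid}
For every $a\in\Gamma$, we have $P(a)\subseteq\dcl(a)$.
\end{proposition}

\begin{example}\label{ex:pairs}
The unordered pairs from an infinite set form a primitive finitely homogeneous structure of rank 2, with algebraicity, in which the stabilizer of $\{1,2\}$ swaps its coordinates $1$ and $2$. It is not binary. If $a=\{1,2\}$, $b=\{1,3\}$, $c=\{2,3\}$ and $d=\{1,4\}$, then $c$ and $d$ have the same type over $a$ and over $b$, but not over $ab$.
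\end{example}

We will rebuild these four points from any failure of the proposition. The next lemma supplies the automorphism that plays the part of the transposition $(2\,3)$.

\begin{lemma}\label{lemma:twins}
Let $a\in\Gamma$, and let $p,p'\in P(a)$ with $p\equiv_a p'$. If $A\subset\Geq$ is finite and $p,p'\notin P(A)$, then $p\equiv_{aA}p'$.
\end{lemma}
\begin{proof}
Choose a finite real set $A'$ with $A\subseteq\dcl(A')$ and $A'\ind_A a$. By \eqref{eq:dictionary}, $p,p'\notin P(A')$. So we may assume $A$ is real.

Take $\sigma\in G_a$ with $\sigma p=p'$. Let $D=\{q\in P(a): q\not\geq p\}$, which is a down-set, and let $B=A\cup\sigma^{-1}A\cup D$. The down-set $P(B)=P(A)\cup\sigma^{-1}P(A)\cup D$ omits $p$, so $P(a)\cap P(B)=D$. Choose $b\equiv_B a$ with $b\ind_B a$. Then $D\subseteq P(b)$, and so $P(a)\cap P(b)=D$ by \eqref{eq:dictionary}. Thus $p$ is the least element of $P(a)\setminus P(b)$, and $p'$ is the least element of $P(a)\setminus P(\sigma b)$.

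Applying $\sigma$ to $b\equiv_{\sigma^{-1}A}a$ gives $\sigma b\equiv_A a\equiv_A b$. Also $\sigma b\equiv_a b$. By \eqref{eq:binary}, some $\tau\in G_{aA}$ takes $b$ to $\sigma b$. It takes $P(a)\setminus P(b)$ to $P(a)\setminus P(\sigma b)$, and hence $p$ to $p'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Suppose $p\in P(a)$, $\sigma\in G_a$ and $p'=\sigma p\neq p$. Choose $d\equiv_p a$ with $d\ind_p a$. Then choose $c\equiv_{ap'}\sigma d$ with $c\ind_a d$, which is possible as $p'\in\acl(a)$. By \eqref{eq:dictionary},
\[ P(a)\cap P(d)=P(p),\qquad P(a)\cap P(c)=P(p'),\qquad P(c)\cap P(d)\subseteq P(a). \]
It follows that $P(c)\cap P(d)\subseteq P(p)\cap P(p')$.

We have $cp'\equiv dp\equiv ap$. So $p'\notin\dcl(c)$, and there is a $p''\in P(c)$ with $p''\neq p'$ and $p''\equiv_c p'$. The coordinates $p,p',p''$ are conjugate, and so have the same rank $r$. Since $p\neq p'$, every element of $P(p)\cap P(p')$ has rank less than $r$. As $p',p''\in P(c)$, neither of them lies in $P(d)=P(dp)$.

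By Lemma \ref{lemma:twins}, applied to the point $c$ and the set $\{d,p\}$, there is a $\tau\in G$ fixing $c,d,p$ with $\tau p'=p''$. Let $b=\tau a$. Then $bc\equiv ac\equiv ad\equiv bd$, so $c\equiv_{ab}d$ by \eqref{eq:binary}. On the other hand, applying $\tau$ gives $P(b)\cap P(d)=P(p)$ and $P(b)\cap P(c)=P(p'')$. Thus
\[ P(a)\cap P(b)\cap P(d)=P(p),\qquad P(a)\cap P(b)\cap P(c)=P(p')\cap P(p''). \]
The first set has $r$ elements and the second has fewer, contradicting $c\equiv_{ab}d$.
\end{proof}

We can now turn coordinates into equivalence relations on $\Gamma$ itself.

\begin{definition}
Let $a\in\Gamma$, and let $D$ be a down-set of $P(a)$. Define $E_D$ on the orbit of $a$ by letting $\sigma a\mathrel{E_D}\tau a$ iff $\sigma$ and $\tau$ agree on $D$. Any points of $\Gamma$ outside this orbit form one further class.
\end{definition}

By Proposition \ref{prop:rigid}, $G_a\leq G_D$, so $E_D$ is well defined. It is invariant, and hence $\emptyset$-definable. The class $a/E_D$ is the $G_D$-orbit of $a$, and its stabilizer is $G_D$. So as an imaginary, $a/E_D$ is interdefinable with an enumeration of $D$. As a subset of $\Gamma$, it has rank $|P(a)\setminus D|$.

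\section{The Primitive Case}

\begin{proof}[Proof of Theorem \ref{thm:prim}]
Fix $a\in\Gamma$. Since $\Gamma$ is infinite and transitive, $P(a)$ is non-empty. Let $p$ be a minimal element of it, so $\rk(p)=1$. Then $E_{\{p\}}$ has infinitely many classes, so by primitivity it is equality. Thus $a$ and $p$ are interdefinable, $\rk(\Gamma)=1$, and $P(a)=\{p\}$.

Every element of $P$ is a coordinate of some point of $\Gamma$, so sending each point to its coordinate is an equivariant bijection $\Gamma\to P$. Identify $\Gamma$ with $P$ in this way. For finite $B\subset\Gamma$, Theorem \ref{thm:coord}(2) then says $\acl(B)\cap\Gamma=B$. Theorem \ref{thm:coord}(1) says that each imaginary $e$ is interalgebraic with the finite set $P(e)\subset\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nip}]
Simon proved that for each $n$ there are, up to bi-definability, only finitely many primitive $\omega$-categorical NIP structures of rank 1 with at most $n$ 4-types \cite[Theorem 1.2]{Simon}. Our structures have rank 1 by Theorem \ref{thm:prim}, and the language bounds their number of 4-types. Finally, an $\omega$-categorical structure has only finitely many $\emptyset$-definable relations of arity at most 2. So each bi-definability class contains only finitely many structures in the given language, up to isomorphism.
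\end{proof}

\section{The Imprimitive Case}

\begin{proof}[Proof of Theorem \ref{thm:imprim}]
$(1)$ The set $[a]_B$ is $B$-definable and contains $a$, so $\rk([a]_B)\geq\rk(a/B)$. For the converse, let $D_b=P(a)\cap P(b)$ for $b\in B$, and let $D=\bigcup_b D_b=P(a)\cap P(B)$. By Proposition \ref{prop:rigid}, $D_b\subseteq\dcl(b)$, so the class $a/E_{D_b}$ is $b$-definable. The class $a/E_\emptyset$ is $\emptyset$-definable. The intersection of all these classes is $a/E_D$, which therefore contains $[a]_B$. Its rank is $|P(a)\setminus D|=\rk(a/B)$.

$(2)$ Fix $a\in\Gamma$, and assign to each $\emptyset$-definable equivalence relation $E$ the down-set $P(a/E)\subseteq P(a)$. By transitivity, all $E$-classes are conjugate, and the stabilizer of $a/E$ acts transitively on that class. Hence
\[ E\preceq F\iff a/F\in\acl(a/E)\iff P(a/F)\subseteq P(a/E). \]
Every down-set $D$ of $P(a)$ arises, as $P(a/E_D)=D$. So the commensurability classes are anti-isomorphic to the down-sets of $P(a)$, which form a distributive lattice of length $|P(a)|=\rk(\Gamma)$.

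$(3)$ Let $E_1,\dots,E_m$ be the $\emptyset$-definable equivalence relations other than equality, and let $E_*$ be their intersection. Suppose $\Gamma$ has no algebraicity. Given $a\in\Gamma$, choose $b_i\neq a$ in $a/E_i$ for each $i$. The class $a/E_*$ is definable over $b_1,\dots,b_m$ and contains $a$, so it is infinite.

Conversely, suppose the $E_*$-classes are infinite, and let $a\in\Gamma$ be algebraic over a finite $B\subset\Gamma$. By (1), $[a]_B$ is finite, so one of the relations used to define it is equality. Since $a\notin\dcl(\emptyset)$, this means $a\in\dcl(b)$ for some $b\in B$. As $\rk(a)=\rk(b)$, we get $\acl(a)=\acl(b)$. Having the same algebraic closure is a $\emptyset$-definable equivalence relation on $\Gamma$ with finite classes, so it is equality. Thus $a=b\in B$.
\end{proof}

\begin{corollary}\label{cor:distributive}
Let $\Gamma$ be transitive, with lattice of $\emptyset$-definable equivalence relations $\Lambda$. Suppose that whenever $E<F$ in $\Lambda$, each $F$-class contains infinitely many $E$-classes. Then $\Lambda$ is distributive, of length $\rk(\Gamma)$.
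\end{corollary}
\begin{proof}
If $E\preceq F$, then each $E$-class contains only finitely many $(E\wedge F)$-classes, so $E=E\wedge F$. Thus $\preceq$ is the order of $\Lambda$, and Theorem \ref{thm:imprim}(2) applies.
\end{proof}

For permutation structures, distributivity was conjectured in \cite{BraunLat} and proved in \cite{BS}. Corollary \ref{cor:distributive} shows that it does not depend on the orders. No more can be said about the lattice, since every finite distributive lattice occurs \cite{BraunLat}. Some allowance for finite index is needed: the Klein four-group with its three partitions into pairs is binary homogeneous, and remains so when each point is replaced by an infinite class.

Our results describe imaginaries only up to interalgebraicity, and so leave open whether naming parameters can create equivalence relations with finitely many classes. This suggests the following strengthening of Theorem \ref{thm:prim}.

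\begin{question}
Let $\Gamma$ be an infinite primitive binary homogeneous structure, and let $B\subset\Gamma$ be finite. Does $G_B$ act primitively on each of its orbits?
\end{question}

\begin{thebibliography}{99}

\bibitem{BFM} J.~T. Baldwin, J.~Freitag, and S.~Mutchnik. Simple homogeneous structures and indiscernible sequence invariants. arXiv:2405.08211.

\bibitem{BraunLat} S.~Braunfeld. The lattice of definable equivalence relations in homogeneous $n$-dimensional permutation structures. \textit{Electron. J. Combin.} 23(4), 2016.

\bibitem{Braun3} S.~Braunfeld. Homogeneous 3-dimensional permutation structures. \textit{Electron. J. Combin.} 25(2), 2018.

\bibitem{BS} S.~Braunfeld and P.~Simon. The classification of homogeneous finite-dimensional permutation structures. \textit{Electron. J. Combin.} 27(1), 2020.

\bibitem{CameronBook} P.~J. Cameron. \textit{Oligomorphic Permutation Groups}. Cambridge University Press, 1990.

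\bibitem{Cameron} P.~J. Cameron. Homogeneous permutations. \textit{Electron. J. Combin.} 9(2), 2002.

\bibitem{Che98} G.~Cherlin. The classification of countable homogeneous directed graphs and countable homogeneous $n$-tournaments. \textit{Mem. Amer. Math. Soc.} 131(621), 1998.

\bibitem{Che22} G.~Cherlin. \textit{Homogeneous Ordered Graphs, Metrically Homogeneous Graphs, and Beyond}, Volumes I and II. Cambridge University Press, 2022.

\bibitem{CHL} G.~Cherlin, L.~Harrington, and A.~H. Lachlan. $\aleph_0$-categorical, $\aleph_0$-stable structures. \textit{Ann. Pure Appl. Logic} 28, 1985.

\bibitem{CH} G.~Cherlin and E.~Hrushovski. \textit{Finite Structures with Few Types}. Princeton University Press, 2003.

\bibitem{Goode} J.~B. Goode. Some trivial considerations. \textit{J. Symbolic Logic} 56, 1991.

\bibitem{GRS} R.~L. Graham, B.~L. Rothschild, and J.~H. Spencer. \textit{Ramsey Theory}, second edition. Wiley, 1990.

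\bibitem{Gratzer} G.~Gr\"atzer. \textit{Lattice Theory: Foundation}. Birkh\"auser, 2011.

\bibitem{Henson} C.~W. Henson. Countable homogeneous relational structures and $\aleph_0$-categorical theories. \textit{J. Symbolic Logic} 37, 1972.

\bibitem{KopPrim} V.~Koponen. Binary primitive homogeneous simple structures. \textit{J. Symbolic Logic} 82, 2017.

\bibitem{KopBin} V.~Koponen. Binary simple homogeneous structures. \textit{Ann. Pure Appl. Logic} 169, 2018.

\bibitem{Mac} D.~Macpherson. Interpreting groups in $\omega$-categorical structures. \textit{J. Symbolic Logic} 56, 1991.

\bibitem{OS} A.~Onshuus and P.~Simon. Dependent finitely homogeneous rosy structures. arXiv:2107.02727.

\bibitem{Simon} P.~Simon. NIP $\omega$-categorical structures: the rank 1 case. \textit{Proc. London Math. Soc.} 125, 2022. arXiv:1807.07102.

\bibitem{Thomas} S.~Thomas. The nonexistence of a binary homogeneous pseudoplane. \textit{Math. Logic Quart.} 44, 1998.

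\end{thebibliography}

\end{document}
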